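\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\Sm}{\mathcal S}
\newcommand{\ball}{\mathsf B}
\newcommand{\eps}{\epsilon}
\newcommand{\rn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Div}{div}

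\title{Navier--Stokes as a limit of Euler with a small-scale\\ fractional transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a divergence-free transport noise which is fractional in time, with any Hurst parameter $H\in(\frac13,1)$, turns into an eddy viscosity as its correlation length tends to zero. Without any molecular dissipation, passive scalars on $\R^d$ converge to the heat equation, and the Euler equations on $\R^2$ converge to the deterministic Navier--Stokes equations. The viscosity is strictly positive and constant in time. This answers a question of Flandoli and Russo. The proof rests on an invariance principle for a tracer particle, which also covers stationary Gaussian velocity fields whose time correlations decay slowly or not at all.
\end{abstract}
\noindent{\it Keywords.} transport noise, fractional Brownian motion, eddy viscosity, rough paths, homogenisation, turbulent diffusion

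\tableofcontents

\section{Introduction}

A fluid stirred at very small scales is expected to behave, at large scales, as if it were more viscous. For transport noise that is white in time, this is a theorem. Galeati \cite{Gal} obtained the heat equation from the stochastic transport equation, and Flandoli, Galeati and Luo \cite{FGL,FGL2} obtained the two-dimensional Navier--Stokes equations from the stochastic Euler equations. The same limit underlies results on the suppression of blow-up \cite{FL,Agr}. In these works the viscosity is the It\^o--Stratonovich corrector, and what remains of the noise is a small martingale.

Flandoli and Russo \cite{FR} posed the problem of finding the corresponding limit when Brownian motion is replaced by fractional Brownian motion (fBM), first for passive scalars and then for the Euler equations. They treated spatially constant vector fields, for which the transport operators commute. The mean then solves a heat equation with diffusivity proportional to $t^{2H-1}$. A small-scale noise is far from commutative, and simulations by Cifani and Flandoli \cite{CF} suggest that it produces ordinary diffusion instead.

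We solve this problem on the whole space. Let $d\ge2$ and let $W$ be a centred Gaussian vector field on $\R\times\R^d$ with
\begin{equation}\label{eq:cov}
\E[W_t(x)\otimes W_s(y)]=\E[B_tB_s]\,Q(x-y),\qquad
Q(x)=\int_{\R^d}e^{ik\cdot x}\Big(I-\frac{k\otimes k}{|k|^2}\Big)g(|k|)\,dk,
\end{equation}
where $B$ is, for example, a real fBM. We study
\begin{equation}\label{eq:main}
d\theta^\eps+b^\eps\cdot\nabla\theta^\eps\,dt+d\mathbf W^\eps\cdot\nabla\theta^\eps=0,
\qquad W^\eps_t(x)=\eps\,W_{t/\eps^2}(x/\eps).
\end{equation}
The choice $b^\eps=0$ describes a passive scalar. The choice $d=2$, $b^\eps=K*\theta^\eps$, with $K$ the Biot--Savart kernel, gives the Euler equations in vorticity form. For fBM, the noise $W^\eps$ has the law of $\eps^{1-2H}W_t(x/\eps)$. When $H=\frac12$ and $g=\mathbf 1_{[1,2]}$, this is the usual scaling, in which a noise of fixed intensity occupies the wave numbers $\eps^{-1}\le|k|\le2\eps^{-1}$.

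For $H\ne\frac12$ there is no It\^o corrector, and the viscosity has to come from the long-time motion of a particle in the field $W$. This is the classical problem of turbulent diffusion. With positive molecular diffusivity, ergodicity and a stationary stream matrix with enough integrability suffice; see \cite{LOY,KLO}. With zero diffusivity and no small parameter, the invariance principles known to us require a finite range of dependence in time \cite{KP}, or a Markovian field \cite{FK,Kor}. Fractional noise has neither property. Fluid equations with fractional transport noise were derived from slow/fast systems in \cite{LS,LT}. There the spatial scale of the noise is fixed, and the noise survives in the limit.

\medskip
\noindent{\bf Main Results.} The following assumption is in force throughout.

\begin{assumption}\label{ass}
The function $g\ge0$ is not almost everywhere zero, and $\int(|k|^{-2}+|k|^j)g(|k|)\,dk<\infty$ for all $j\ge0$. The process $B$ is of one of two kinds.
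\begin{itemize}
\item[(F)] $B$ is a two-sided fBM with Hurst parameter $H\in(\frac13,1)$.
\item[(S)] $B_0=0$ and $\dot B$ is a centred stationary Gaussian process whose finite spectral measure $\nu$ satisfies, for some $c>0$ and some integer $\ell\ge2$,
\begin{equation}\label{eq:spec}
\nu(d\xi)\ge c\,\xi^2(1+\xi^2)^{-\ell}\,d\xi .
\end{equation}
\end{itemize}
\end{assumption}

Case (S) contains the fractional Ornstein--Uhlenbeck process of \cite{LS}, the correlations $(1+|t|)^{-a}$ for every $a>0$, and the correlations $1+a e^{-|t|}$, which do not decay. Our first result concerns the tracer $dX_t=d\mathbf W_t(X_t)$, $X_0=0$.

\begin{atheorem}\label{thm:A}
There is a constant $\kappa\in(0,\infty)$ such that $\eps X_{\cdot/\eps^2}$ converges in law in $C([0,T];\R^d)$, for every $T$, to a Brownian motion with covariance $2\kappa tI$. Moreover, $\E|X_t|^q\le C_qt^{q/2}$ for all $t\ge1$ and $q\geq 1$.
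\end{atheorem}

The same constant is the eddy viscosity in our main theorem, which is proved in Section~\ref{sec:B}.

\begin{atheorem}\label{thm:B}
Let $t\ge0$, $\varphi\in C_c^\infty(\R^d)$ and $1\le q<\infty$.
\begin{itemize}
\item[(i)] Let $\theta_0\in L^\infty(\R^d)$, and let $\theta^\eps$ be the rough path solution of \eqref{eq:main} with $b^\eps=0$ and initial value $\theta_0$. Then $\<\theta^\eps_t,\varphi\>\to\<e^{\kappa t\Delta}\theta_0,\varphi\>$ in $L^q(\Omega)$.
\item[(ii)] Let $d=2$ and $\omega_0\in L^1\cap L^\infty$. Let $\omega^\eps$ be adapted rough path solutions of \eqref{eq:main} with $b^\eps=u^\eps=K*\omega^\eps$ and initial value $\omega_0$, such that $\|\omega^\eps_s\|_{L^1\cap L^\infty}\le\|\omega_0\|_{L^1\cap L^\infty}$ for all $s$. Let $\omega$ solve
\begin{equation}\label{eq:NS}
\partial_t\omega+u\cdot\nabla\omega=\kappa\Delta\omega,\qquad u=K*\omega,\qquad\omega|_{t=0}=\omega_0.
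\end{equation}
Then $\<\omega^\eps_t,\varphi\>\to\<\omega_t,\varphi\>$ and $\sup_{|x|\le R}|u^\eps_t(x)-u_t(x)|\to0$ in $L^q(\Omega)$, for every $R$.
\end{itemize}
\end{atheorem}

Existence of solutions is discussed in Remark~\ref{rem:ex}. The notion of solution is that of Li and Sobczak \cite{LS}, transposed to \eqref{eq:main}. The lift $\mathbf W^\eps$ takes values in a Hilbert space $E$ of vector fields, specified in Section~\ref{sec:flow}.

\begin{definition}\label{def:sol}
Let $b^\eps$ be bounded and divergence free. A bounded, weak-$*$ continuous path $\theta$ in $L^\infty(\R^d)$ is a \emph{rough path solution} of \eqref{eq:main} if, for each $\varphi\in C^3_c$, the pair
\[
y_t(w)=\<\theta_t,w\cdot\nabla\varphi\>,\qquad
y'_t(w\otimes w')=\<\theta_t,w\cdot\nabla(w'\cdot\nabla\varphi)\>,\qquad w,w'\in E,
\]
is controlled by $W^\eps$, and
\begin{equation}\label{eq:weak}
\<\theta_t-\theta_s,\varphi\>=\int_s^t\<\theta_r,b^\eps_r\cdot\nabla\varphi\>\,dr+\int_s^ty_r\,d\mathbf W^\eps_r .
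\end{equation}
The controlled norm on $[0,T]$ is required to be at most $C_{T,R}\|\varphi\|_{C^3}$ when $\varphi$ is supported in $\{|x|\le R\}$. A random solution is \emph{adapted} if $\theta_t$ is a measurable function of $(W^\eps_r)_{0\le r\le t}$.
\end{definition}

As in \cite{LS}, the tested solution is a controlled rough path. Hence \eqref{eq:weak} is a pathwise identity, and we may insert test functions that depend on the whole future of the noise. We also split a function by a smoothing operator, with the rough expansion applied only to the smooth part; this device resembles one in \cite{LS} and goes back to \cite{BG}.

The freedom to anticipate is used as follows. We write $W$ as a field $Y$, which carries all the memory, plus independent pieces supported in unit time intervals. Given the whole of $Y$, the tracer is a Markov chain in a random environment. Its ellipticity has no uniform lower bound, so results such as \cite{KT} do not apply. We replace ellipticity by an integration by parts formula of Bismut type \cite{Bis}. The rough expansion yields a weak sector estimate. Together they give a forward--backward martingale decomposition in the spirit of Lyons and Zheng \cite{LZ}, and then correctors in the sense of Kipnis and Varadhan \cite{KV}. These $Y$-measurable correctors are what we insert into \eqref{eq:weak}.

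\section{Preliminaries}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\ball_R$ for the closed ball of radius $R$ about the origin, and $W_{s,t}=W_t-W_s$. Let $\mathcal K$ be the Cameron--Martin space of a Gaussian field with covariance $Q$. Its norm is translation invariant, and it embeds in $C^j_b$ for every $j$.

\subsection{Splitting the noise}

Let $(h_j)$ be an orthonormal basis of $H^\ell_0(0,1)$, extended by zero, where $\ell=2$ in case (F). Let $G_{n,j}$ be independent centred Gaussian fields with covariance $Q$. Set
\[
G_n(t,x)=c_0\sum_jh_j(t)G_{n,j}(x),\qquad n\in\Z .
\]

\begin{lemma}\label{lem:split}
If $c_0>0$ is small, there is a centred Gaussian field $Y$, independent of $(G_n)$, such that $Y_t+\sum_nG_n(t-n,\cdot)$ has the law of $W$. The law of $(Y,(G_n))$ is invariant under the shifts $\tau_{n,x}$, $(n,x)\in\Z\times\R^d$, given by
\[
Y\mapsto Y_{n,n+\cdot}(x+\cdot),\qquad G_k\mapsto G_{k+n}(\cdot,x+\cdot).
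\]
It is mixing under the spatial shifts $\tau_{0,x}$.
\end{lemma}

\begin{proof}
In both cases $\operatorname{Var}\int\psi\,dB=\int|\hat\psi|^2d\nu$ for $\psi\in C_c^\infty(\R)$, and \eqref{eq:spec} holds. Indeed, in case (F) we have $\nu=c_H|\xi|^{1-2H}d\xi$. The functions $h_j(\cdot-n)$ are orthonormal in $H^\ell(\R)$, so Bessel's inequality gives
\[
\sum_{n,j}\Big|\int\psi(t)\dot h_j(t-n)\,dt\Big|^2\le\|\psi'\|_{H^{-\ell}}^2\lesssim\int|\hat\psi|^2d\nu .
\]
Thus, for small $c_0$, the kernel $\E[B_tB_s]-c_0^2\sum_{n,j}h_j(t-n)h_j(s-n)$ is positive semidefinite. Let $Y$ have this covariance in time and covariance $Q$ in space. Invariance is immediate, since the $h_j$ vanish at the integers. Mixing holds because the system is Gaussian and $Q(x)\to0$ as $|x|\to\infty$.
\end{proof}

From now on $\Omega$ is the canonical space of $(Y,(G_n))$, and $W$ is the above sum. We put $\G_n=\sigma(Y,\,G_k:0\le k<n)$ for $0\le n\le\infty$, and $\E_Y=\E[\,\cdot\,|\G_0]$. The restriction of $W$ to $[0,n]$ is $\G_n$-measurable.

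\subsection{The Gaussian rough path lift and its flow}\label{sec:flow}

Let $\rho=\frac1{2H}\vee1$ in case (F), and $\rho=1$ in case (S). Fix $\alpha\in(\frac13,\frac1{2\rho})$, with $2\alpha>H$ in case (F). Let $E$ be the Hilbert space of divergence-free fields with
\[
\|w\|_E^2=\sum_{j\le d+7}\int|\nabla^jw|^2(1+|x|)^{-d-1}dx<\infty .
\]
Then $W_t=\sum_i\sqrt{\lambda_i}\,e_iB^i_t$, where the $e_i$ are orthonormal in $E$, $\sum_i\lambda_i<\infty$, and the $B^i$ are independent copies of $B$. The covariance of $B$ has $\rho$-variation $O(|t-s|^{1/\rho})$ on $[s,t]^2\subset[0,1]^2$.

We use the following facts from \cite[Chapters 10 and 11]{FH} and \cite[Chapter 15]{FV}. The estimates for the lift are componentwise and are summed using $\sum_i\lambda_i<\infty$, as in \cite[Section 2.2]{LS}.
\begin{itemize}
\item $W$ has a geometric lift $\mathbf W=(W,\mathbb W)$, which is an almost sure limit of lifts of dyadic piecewise linear approximations. Its homogeneous H\"older norm $\rn{\mathbf W}_\alpha$ on $[0,1]$ has all moments.
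\item On a set of full measure, adding any Cameron--Martin path $h$ to $W$ changes the lift into its translate $T_h\mathbf W$. On each interval,
$\rn{T_h\mathbf W}_{1/\alpha\text{-var}}\lesssim\rn{\mathbf W}_{1/\alpha\text{-var}}+\|h\|_{\rho\text{-var}}$.
\item The $\rho$-variation of $h:[0,1]\to\mathcal K$ is bounded by a constant times its Cameron--Martin norm.
\end{itemize}
The last bound passes from scalar to $\mathcal K$-valued paths by writing $\|h_{s,t}\|_{\mathcal K}^\rho=c\,\E|\sum_i\gamma_ih^i_{s,t}|^\rho$, with $h^i$ the coordinates of $h$ and $\gamma_i$ independent standard Gaussians. We denote by $\mathbb W_{s,t}(x)$ the matrix $\int_s^tW_{s,r}(x)\otimes dW_r(x)$.

\begin{lemma}\label{lem:flow}
Almost surely, $dX=d\mathbf W(X)$ generates a flow $\Phi_{s,t}$ of volume-preserving $C^3$ diffeomorphisms of $\R^d$. There is a random variable $\Lambda\ge1$ with all moments such that, for $0\le s\le r\le t\le1$,
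\begin{equation}\label{eq:flow}
\begin{gathered}
|\Phi_{s,t}(0)-\Phi_{s,r}(0)|+|\nabla\Phi_{s,t}(0)-\nabla\Phi_{s,r}(0)|\le\Lambda|t-r|^\alpha,\\
|\nabla^2\Phi_{s,t}(0)|\le\Lambda,\qquad|\Phi_{s,t}(0)-W_{s,t}(0)|\le\Lambda|t-s|^{2\alpha}.
\end{gathered}
\end{equation}
For all $F\in C^2(\R^d;\R^d)$, the rough integral $I_{s,t}(F)=\int_s^tF(\Phi_{s,r}(0))\cdot d\Phi_{s,r}(0)$ satisfies $|I_{s,t}(F)|\le\Lambda\|F\|_{C^2(\ball_\Lambda)}$ and
\begin{equation}\label{eq:exp}
\big|I_{s,t}(F)-(F\cdot W_{s,t})(0)-\Div(\mathbb W_{s,t}F)(0)\big|\le\Lambda\|F\|_{C^2(\ball_\Lambda)}|t-s|^{3\alpha}.
\end{equation}
Pathwise, the analogous bounds hold uniformly over bounded sets of times and starting points.
\end{lemma}

\begin{proof}
\textit{Step 1: Non-explosion.}
The coefficient of the equation is evaluation at $x$, which is a $C^6$ map from $\R^d$ to $\mathcal L(E,\R^d)$. Let $\mathbf W^z$ be the lift of $W(z+\cdot)$, for $z\in\Z^d$. The local theory of rough differential equations gives $c_1>0$ with the following property. If $\rn{\mathbf W^z}_{1/\alpha\text{-var}}\le c_1$ on an interval, then on that interval solutions starting within distance $d$ of $z$ move by at most $1$, and their first two derivatives in the initial point are bounded by $2$.

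Let $N_R$ be the least number of intervals in a partition of $[0,1]$ on which this smallness holds for all $|z|\le2R+d$. Put $\Theta_R=\max_{|z|\le2R+d}\rn{\mathbf W^z}_\alpha$. The variables in the maximum are identically distributed and have all moments. Hence $\Theta_R=O(R^\delta)$ for every $\delta>0$, both almost surely and in every $L^q$. It follows that $N_R\lesssim1+\Theta_R^{1/\alpha}=o(R)$.

If $N_R\le R$, solutions starting in $\ball_R$ stay in $\ball_{2R}$, forwards and backwards in time, and their first two derivatives are at most $C^R$. This gives the flow. It preserves volume because the approximating fields are divergence free. The event on which $\Theta_R$ grows subpolynomially for every unit time interval is invariant under the $\tau_{n,x}$, and under adding Lipschitz $\mathcal K$-valued paths to $W$.

\step{Step 2: Integrability.}
We follow Cass, Litterer and Lyons \cite{CLL}. Let $\mu_R=O(R^\delta)$ be a median of $\Theta_R$. By Borell's inequality, outside an event of probability $e^{-r^2/2}$ we can write $W=w+h$, where $\Theta_R(w)\le\mu_R$ and $h$ has Cameron--Martin norm at most $r$. Since the norm of $\mathcal K$ is translation invariant,
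\[
\rn{\mathbf W^z}_{1/\alpha\text{-var};[s,t]}\lesssim\mu_R|t-s|^\alpha+\|h\|_{\rho\text{-var};[s,t];\mathcal K},\qquad|z|\le2R+d.
\]
Hence $N_R\lesssim1+\mu_R^{1/\alpha}+r^\rho$, and so $\PP(N_R>R)\le\exp(-cR^{2/\rho})$ for large $R$. As $\rho<2$, the least integer $R_*\geq1$ with $N_{R_*}\le R_*$ has all exponential moments. The usual estimates for rough equations and rough integrals \cite[Chapters 4 and 8]{FH} now give the stated bounds, with $\Lambda=C^{R_*}(1+\Theta_{R_*})^C$.
\end{proof}

\subsection{Stationary calculus}

A random variable $f$ defines the fields $f_n(x)=f\circ\tau_{n,x}$ and $f(x)=f_0(x)$. Let $\nabla$ be the generator of the spatial shifts, and let $\mathbb H^p$ be its domain in $L^p(\Omega)$. Then $\E\nabla f=0$ for $f\in\mathbb H^1$. Let $\mathcal C$ consist of those $f$ whose field is smooth, with a deterministic bound on the field and on each derivative. By truncation and mollification, $\mathcal C$ is dense in $L^p$ and in $\mathbb H^p$ for $p<\infty$. These operations preserve $Y$-measurability.

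Fix a smooth even probability density $\eta$ supported in $\ball_1$, and define the smoothing operators $\Sm_Rf=\int\eta(y)f(Ry)\,dy$. They are symmetric. For $L\ge1$ and $j\ge0$ they satisfy
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|f-\Sm_Rf\|_p\le R\|\nabla f\|_p,\qquad\|\nabla\Sm_Rf\|_p\lesssim R^{-1}\|f\|_p,\\
\Big\|\sup_{x\in\ball_{LR}}R^j|\nabla^j\Sm_Rf(x)|\Big\|_p\lesssim L^d\|f\|_p .
\end{gathered}
\end{equation}
For the last bound, the supremum is at most $CR^{-d}\int_{\ball_{(L+1)R}}|f|$.

Incompressibility gives the classical identity \cite{PS}
\begin{equation}\label{eq:PS}
\E f(\Phi_{s,t}(0))=\E f,\qquad f\in L^1(\Omega).
\end{equation}
To see this, let $\square$ be the unit cube and write $\Phi=\Phi_{s,t}$. The left-hand side equals
\[
\E\int_\square f(\Phi(x))\,dx=\sum_{z\in\Z^d}\E\int_{\square+z}\mathbf 1_\square(\Phi^{-1}y)f(y)\,dy
=\sum_{z\in\Z^d}\E\int_{\square}\mathbf 1_{\square-z}(\Phi^{-1}y)f(y)\,dy=\E f .
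\]

With $X_t=\Phi_{0,t}(0)$, define
\[
Uf=f_1(X_1),\qquad\Sigma_nf=\sum_{k<n}U^kf,\qquad Pf=\E_YUf,\qquad V=\E_YX_1 .
\]
By \eqref{eq:PS}, $U$ is composition with a measure-preserving map of $\Omega$. The flow property gives $U^nf=f_n(X_n)$ and $X_n=\Sigma_nX_1$. The fields $(G_k)_{k\ge n}$ are homogeneous and independent of $\G_n$, so
\begin{equation}\label{eq:Markov}
\E[U^nF\,|\,\G_n]=U^n\E_YF\qquad\text{for $\G_\infty$-measurable }F\in L^1.
\end{equation}

We call $m\in L^2$ an \emph{innovation} if it is $\G_1$-measurable and $\E_Ym=0$. By \eqref{eq:Markov}, $\Sigma_nm$ is then a martingale. Hence $\|\Sigma_nm\|_2=\sqrt n\,\|m\|_2$, and Burkholder's inequality gives $\|\Sigma_nm\|_q\lesssim\sqrt n\,\|m\|_q$ for $q\ge2$. Truncating and recentring shows that bounded innovations are dense among all innovations.

\section{Rough path solutions and their Lagrangian form}

This section extends \eqref{eq:weak} to test functions that move with the flow. By scaling it is enough to treat $\eps=1$, and we write $b$ for the drift.

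\begin{proposition}\label{prop:dual}
A bounded, weak-$*$ continuous $\theta$ is a rough path solution if and only if, for all $\varphi\in C^3_c$ and $0\le s\le t$,
\begin{equation}\label{eq:dual}
\<\theta_t,\varphi\>=\<\theta_s,\varphi\circ\Phi_{s,t}\>+\int_s^t\<\theta_r,b_r\cdot\nabla(\varphi\circ\Phi_{r,t})\>\,dr .
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal A_{r,r'}\psi=W_{r,r'}\cdot\nabla\psi+\Div(\mathbb W_{r,r'}\nabla\psi)$. The chain rule and \eqref{eq:exp} with $F=\nabla\psi$ give
\begin{equation}\label{eq:Taylor}
\psi\circ\Phi_{r,r'}=\psi+\mathcal A_{r,r'}\psi+O(\|\psi\|_{C^3}|r'-r|^{3\alpha}),
\end{equation}
locally uniformly. Since the elements of $E$ are divergence free, $\<\theta_r,\mathcal A_{r,r'}\psi\>$ is the term $y_rW_{r,r'}+y'_r\mathbb W_{r,r'}$ of the compensated Riemann sums in \eqref{eq:weak}.

Let $\theta$ be a solution and set $\varphi_r=\varphi\circ\Phi_{r,t}$. These functions are bounded in $C^3$ and supported in a common ball. Apply the sewing bound to \eqref{eq:weak} on $[r,r']$, with test function $\varphi_{r'}$. Comparing with \eqref{eq:Taylor}, we get
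\[
\<\theta_{r'},\varphi_{r'}\>-\<\theta_r,\varphi_r\>=\int_r^{r'}\<\theta_v,b_v\cdot\nabla\varphi_{r'}\>\,dv+O(|r'-r|^{3\alpha}).
\]
Summing over partitions of $[s,t]$ with vanishing mesh gives \eqref{eq:dual}.

Conversely, \eqref{eq:dual} extends to $C^1_c$. Apply it to $w\cdot\nabla(w'\cdot\nabla\varphi)$ and to $w\cdot\nabla\varphi$, and expand the flow with errors of order $|t-s|^\alpha$ and $|t-s|^{2\alpha}$ respectively. This shows that $(y,y')$ is controlled, with the required bound. Applied to $\varphi$ itself, \eqref{eq:dual} and \eqref{eq:Taylor} give \eqref{eq:weak} up to $O(|t-s|^{3\alpha})$. The error is additive in the interval, so it vanishes.
\end{proof}

\begin{remark}\label{rem:ex}
For $b=0$, the unique solution is $\theta_0\circ\Phi_{0,t}^{-1}$, and it is adapted. For the Euler equations with $\omega_0$ bounded and compactly supported, set $\omega_t=\omega_0\circ(\Phi_{0,t}\circ Z_t)^{-1}$, where $Z$ is the flow of the divergence-free field $(\nabla\Phi_{0,t})^{-1}u_t\circ\Phi_{0,t}$. Since $|u|\lesssim\|\omega_0\|_{L^1\cap L^\infty}$, Step 1 of Lemma~\ref{lem:flow} confines the support to a random ball on finite time intervals. There $\Phi_{0,t}^{\pm1}$ is bounded in $C^2$. The classical log-Lipschitz iteration \cite[Section 2.3]{MP} therefore converges, and its iterates are adapted. The limit satisfies \eqref{eq:dual} and conserves every $L^p$ norm.
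\end{remark}

\section{Functional limit theorem for the tracer}

The proof of Theorem~\ref{thm:A} has three parts: an integration by parts in $G_0$, a weak sector estimate, and the construction of correctors.

\subsection{Integration by parts and ergodicity}

\begin{lemma}\label{lem:ibp}
There is an $\R^d$-valued innovation $M$ with all moments such that, for every $Y$-measurable $f\in L^2$ and every $p\in[1,2)$, both $V$ and $Pf$ belong to $\mathbb H^p$, and
\begin{equation}\label{eq:ibp}
I+\nabla V=\E_Y[X_1\otimes M],\qquad\nabla Pf=\E_Y[(Uf)M].
\end{equation}
\end{lemma}

\begin{proof}
We use Malliavin calculus in the variable $G_0$ only \cite[Sections 1.5, 2.1 and 4.1]{Nua}, with norms integrated also over $Y$. Up to a constant factor in the norm, the Cameron--Martin space is $\mathcal H=H_0^\ell(0,1)\otimes\mathcal K$. Put $J_t=\nabla\Phi_{0,t}(0)$.

\step{Step 1: Differentiability.}
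A shift by $k\in\mathcal H$ adds to the equation the drift $\dot k_t(x)$, which is bounded together with its spatial derivatives. So the flow is continuously differentiable along $\mathcal H$, with
\[
\mathcal D_k\Phi_{0,t}(x)=\int_0^t\nabla\Phi_{r,t}(\Phi_{0,r}(x))\,\dot k_r(\Phi_{0,r}(x))\,dr .
\]
Differentiating in $x$ gives $\mathcal D_kJ_t$. By \eqref{eq:flow}, \eqref{eq:PS} and $\det J_t=1$, the variables $X_t$ and $J_t^{\pm1}$ are bounded in $\mathbb D^{1,q}$ for every $q$, uniformly in $t\le1$. Moreover,
\[
\mathcal D_kX_1=J_1\mathcal Lk,\qquad\mathcal Lk=\int_0^1J_t^{-1}\dot k_t(X_t)\,dt .
\]
The functional $k\mapsto\dot k_t(x)$ is bounded on $\mathcal H$ and depends smoothly on $x$, with uniform bounds. Hence $\mathcal L\in\mathbb D^{1,q}(\mathcal H\otimes\R^d)$ for all $q$.

\step{Step 2: The tracer moves.}
We claim that $\PP(\sup_{t\le1}|X_t|\le\delta)=O(\delta^q)$ for every $q$. For any $L$, the Gaussian vector $(W_{j/L}(0))_{1\le j\le L}$ is nondegenerate, by \eqref{eq:spec}.

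In case (F), put $t_0=\delta^{1/(2\alpha)}$. On the event in question, \eqref{eq:flow} gives
\[
t_0^{-H}|W_{jt_0/L}(0)|\le(1+\Lambda)\,\delta^{1-H/(2\alpha)},\qquad1\le j\le L .
\]
The exponent is positive, and by self-similarity the law of the vector on the left does not depend on $t_0$. In case (S), the ordinary differential equation gives instead
\[
|W_{j/L}(0)|\le\delta\Big(1+\int_0^1\|\nabla\dot W_t\|_{L^\infty(\ball_1)}\,dt\Big).
\]
In both cases the random factor has all moments and $L$ is arbitrary, which proves the claim.

\step{Step 3: Nondegeneracy.}
By parity, $W_1(0)$ and $\nabla W_1(0)$ are independent. The variance of $T:\nabla W_1(0)$ is a positive multiple of $\int|(I-k\otimes k/|k|^2)Tk|^2g(|k|)\,dk$, which vanishes only for scalar matrices $T$. Hence for each trace-free $T$ there is $w_T\in\mathcal K$ with
\[
w_T(0)=0,\qquad\nabla w_T(0)=T,\qquad\|w_T\|_{\mathcal K}\lesssim|T| .
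\]

Let $\delta=c_2\wedge\sup_{t\le1}|X_t|$, where $c_2$ is a small constant, and choose $t_*\le1$ with $|X_{t_*}|=\delta$. Given a unit vector $\xi$, put $e=J_{t_*}^{-\top}\xi$, so that $|e|\gtrsim\Lambda^{-1}$. Let $T$ be the trace-free part of $e\otimes X_{t_*}/(|e|\delta)$. Then $e\cdot TX_{t_*}\ge(1-\frac1d)|e|\delta$. The function $a_t=\xi\cdot J_t^{-1}w_T(X_t)$ therefore satisfies
\[
a_0=0,\qquad a_{t_*}\ge|e|(\delta/2-C\delta^2)\gtrsim\delta/\Lambda,\qquad\|a\|_{C^\alpha}\lesssim\Lambda^C .
\]
Let $\dot h$ be the difference of two smooth probability densities on $(0,1)$, concentrated within distance $c(\delta/\Lambda^{C+1})^{1/\alpha}$ of $t_*$ and of $0$ respectively. Then $h\in H_0^\ell$, and we can arrange that $\int a\dot h\ge a_{t_*}/2$ and $\|h\|_{H^\ell}\lesssim(\Lambda/\delta)^{C'}$. Testing $\mathcal L$ on $h\otimes w_T$ gives
\[
|\mathcal L^*\xi|_{\mathcal H}\gtrsim(\delta/\Lambda)^{C'+1},
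\]
uniformly in $\xi$. By Step 2, $(\mathcal L\mathcal L^*)^{-1}$ has all moments.

\step{Step 4: The weight.}
Let $v_i$ be the $i$th column of $\mathcal L^*(\mathcal L\mathcal L^*)^{-1}$. It lies in $\mathbb D^{1,q}(\mathcal H)$ for every $q$. Its Skorokhod integral $M_i$ is an innovation, and it has all moments by Meyer's inequality. Since $\mathcal D_{v_i}X_1$ is the $i$th column of $J_1$,
\[
\E_Y[\nabla\psi(X_1)J_1]=\E_Y[\psi(X_1)M]
\]
for every $Y$-measurable $C^1$ function $\psi$ with bounded gradient. Taking $\psi(x)=x$ and $\psi=f_1$ gives \eqref{eq:ibp} for $f\in\mathcal C$. The general case follows by density, because $\nabla$ is closed and $\|(Uf)M\|_p\lesssim\|f\|_2$.
\end{proof}

\begin{lemma}\label{lem:erg}
For each $r\in[0,1]$, the operator $U_rf=f_1(\Phi_{r,r+1}(0))$ is ergodic.
\end{lemma}

\begin{proof}
The isometry $f\mapsto f(X_r)$ intertwines $U_r$ with $U=U_0$, so we may take $r=0$. Let $F=UF\in L^2$. If $F'$ depends only on $Y$ and $(G_k)_{k\ge-n}$, then $U^nF'$ is $\G_\infty$-measurable, and $\|F-U^nF'\|_2=\|F-F'\|_2$. Hence $F$ is $\G_\infty$-measurable.

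Put $f=\E_YF$. By \eqref{eq:Markov}, $\E[F|\G_n]=U^nf$. This martingale has constant $L^2$ norm, so $F=f=Uf=Pf$. Now \eqref{eq:ibp} gives $\nabla f=f\,\E_YM=0$. By Lemma~\ref{lem:split}, $f$ is constant.
\end{proof}

\subsection{A weak sector estimate}

\begin{lemma}\label{lem:incr}
Let $Z=\Phi_{s,t}(0)$ satisfy $\|Z\|_q\le C_qR$ for all $q$. For $1\le p'<p<\infty$ and $f\in\mathbb H^p$,
\[
\|f(Z)-f\|_{p'}\lesssim R\,\|\nabla f\|_p,
\]
with a constant depending only on $d$, $p$, $p'$ and the $C_q$.
\end{lemma}

\begin{proof}
The contribution of $f-\Sm_Rf$ is controlled by \eqref{eq:PS} and \eqref{eq:smooth}. For the smooth part, split according to the events $L-1\le|Z|/R<L$. The mean value theorem, H\"older's inequality and \eqref{eq:smooth} give the bound
\[
CR\,\|\nabla f\|_p\sum_{L\ge1}L^{d+1}\,\PP\big(|Z|\ge(L-1)R\big)^{1/p'-1/p}.\qedhere
\]
\end{proof}

In the next estimate both functions may anticipate the noise.

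\begin{proposition}[weak sector estimate]\label{prop:sector}
Let $p,r\in(1,\infty)$ with $\frac1p+\frac1r<1$. Let $a(x)=\xi\cdot x+\chi(x)$, where $\xi\in\R^d$ and $\chi\in\mathbb H^p$. Then, for all $f\in\mathcal C$,
\begin{equation}\label{eq:sector}
\big|\E[(a(X_1)-a(0))f]\big|\lesssim\|\nabla a\|_p\|\nabla f\|_r .
\end{equation}
\end{proposition}

\begin{proof}
By density we may assume $\chi\in\mathcal C$.

\step{Step 1: The rough parts.}
Write $f=\tilde f+f'$ with $\tilde f=\Sm_1f$, and $a=\tilde a+a'$ with $\tilde a=a*\eta$. Since $\eta$ is even, $a'=\chi-\Sm_1\chi$ is stationary. We have $\|a'\|_p\le\|\nabla a\|_p$ and $\|f'\|_r\le\|\nabla f\|_r$. By \eqref{eq:PS},
\[
\E[(a'(X_1)-a')f]=\E[a'(X_1)(f-f(X_1))].
\]
H\"older's inequality and Lemma~\ref{lem:incr} bound this by the right-hand side of \eqref{eq:sector}. They also bound $\E[(\tilde a(X_1)-\tilde a(0))f']$, since $|\xi|=|\E\nabla a|\le\|\nabla a\|_p$. It remains to treat $\tilde a$ and $\tilde f$.

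\step{Step 2: Comparison with a rough integral.}
Let $F=\tilde f\,\nabla\tilde a$, a stationary vector field with components in $\mathcal C$. By the chain rule,
\[
I_{0,1}(F)-(\tilde a(X_1)-\tilde a(0))\tilde f(0)=I_{0,1}\big((\tilde f-\tilde f(0))\nabla\tilde a\big).
\]
By Lemma~\ref{lem:flow}, the right-hand side is at most $C\Lambda^2\|\nabla\tilde f\|_{C^2(\ball_\Lambda)}\|\nabla\tilde a\|_{C^2(\ball_\Lambda)}$ in absolute value. By \eqref{eq:smooth}, the expectation of this quantity is at most
\[
C\|\nabla a\|_p\|\nabla f\|_r\sum_{L\ge1}L^{2d+2}\,\PP(\Lambda\ge L-1)^{1-1/p-1/r},
\]
and the sum is finite.

\step{Step 3: The mean of the rough integral.}
The part of $I_{0,1}(F)$ coming from $[s,t]$ is the random variable $I_{s,t}(F)$ shifted in space by $X_s$. By \eqref{eq:PS}, $\E I_{0,1}(F)=\sum_{[s,t]\in\pi}\E I_{s,t}(F)$ for every partition $\pi$. In \eqref{eq:exp}, the second-level term is the divergence of a stationary field, so it has mean zero. Letting $|\pi|\to0$, we obtain
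\[
\E I_{0,1}(F)=\E[F\cdot W_1(0)].
\]
Since $\int|k|^{-2}g(|k|)\,dk<\infty$, the skew matrix $\Xi_{ij}=\Delta^{-1}(\partial_jW_1^i-\partial_iW_1^j)$ is a well-defined stationary Gaussian field, and $W_1^i=\sum_j\partial_j\Xi_{ij}$. Integration by parts and skew symmetry give
\[
\E[F\cdot W_1(0)]=-\sum_{i,j}\E[\Xi_{ij}\,\partial_j\tilde f\,\partial_i\tilde a].
\]
H\"older's inequality completes the proof.
\end{proof}

\subsection{Correctors and proof of the functional limit theorem}

\begin{proposition}[moment estimate]\label{prop:mom}
For every $q\ge2$, $\|X_n\|_q\lesssim\sqrt n$.
\end{proposition}

\begin{proof}
Let $r<2$ be the exponent conjugate to $2q$. Proposition~\ref{prop:sector} with $a(x)=x_i$ gives $|\E[Vf]|\lesssim\|\nabla f\|_r$ for $Y$-measurable $f\in\mathcal C$. By density this holds for $Y$-measurable $f\in\mathbb H^r$. The Hahn--Banach theorem provides a $Y$-measurable matrix $\Gamma\in L^{2q}$ such that $\E[Vf]=-\E[\Gamma\nabla f]$ for all these $f$. Write
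\[
X_1=(X_1-N)+N,\qquad N=V+\Gamma M\in L^q .
\]
The first term is an innovation.

For the second, let $F$ be bounded and $\G_\infty$-measurable, and put $f=\E_YF$. By \eqref{eq:Markov} and \eqref{eq:ibp},
\begin{equation}\label{eq:back}
\E[N\,UF]=\E[N\,Uf]=\E[V\,Pf]+\E[\Gamma\nabla Pf]=0 .
\end{equation}
Let $\mathcal F_k$ be the $\sigma$-algebra generated by the variables $U^kF$, for all such $F$. Since $U$ preserves $\G_\infty$-measurability, the $\mathcal F_k$ decrease. The variable $U^kN$ is $\mathcal F_k$-measurable, and \eqref{eq:back} gives $\E[U^kN|\mathcal F_{k+1}]=0$. Thus $X_n$ is the sum of $n$ forward and $n$ backward martingale differences, all bounded in $L^q$. Burkholder's inequality applies to both sums.
\end{proof}

For $\lambda\in(0,1]$, define the $Y$-measurable corrector $\chi^\lambda$ and the innovation $m^\lambda$ by
\begin{equation}\label{eq:chi}
(1+\lambda)\chi^\lambda=V+P\chi^\lambda,\qquad m^\lambda=X_1+U\chi^\lambda-(1+\lambda)\chi^\lambda .
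\end{equation}
The first equation has a unique solution because $P$ is a contraction on $L^2$.

\begin{proposition}[corrector estimate]\label{prop:corr}
There is an innovation $m$ with $\|X_n-\Sigma_nm\|_2=o(\sqrt n)$ and $\E[m\otimes m]=2\kappa I$, where $\kappa>0$. As $\lambda\to0$,
\[
\sqrt\lambda\,\|\chi^\lambda\|_2\to0,\qquad\|m^\lambda-m\|_2\to0,\qquad\nabla\chi^\lambda\text{ converges in }L^{3/2}.
\]
\end{proposition}

\begin{proof}
\textit{Step 1: Uniform bounds.}
Since $\E_YX_n=\sum_{k<n}P^kV$, the definitions give
\begin{gather}
\chi^\lambda=\lambda\sum_{n\ge1}(1+\lambda)^{-n-1}\E_YX_n,\label{eq:abel}\\
\|\Sigma_nm^\lambda-X_n\|_2\le(2+\lambda n)\|\chi^\lambda\|_2 .\label{eq:mn}
\end{gather}
Proposition~\ref{prop:mom} and \eqref{eq:abel} yield $\|\chi^\lambda\|_2\lesssim\lambda^{-1/2}$. Taking $n=\lceil1/\lambda\rceil$ in \eqref{eq:mn} then yields $\|m^\lambda\|_2\lesssim1$. By Lemma~\ref{lem:ibp},
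\begin{equation}\label{eq:grad}
I+(1+\lambda)\nabla\chi^\lambda=\E_Y[m^\lambda\otimes M],
\end{equation}
so $\nabla\chi^\lambda$ is bounded in $L^{3/2}$.

Let $m$ be a weak $L^2$ limit of $m^{\lambda_i}$ along a sequence $\lambda_i\to0$. It is an innovation. By Mazur's lemma, there are convex combinations of $(m^{\lambda_i})_{i\ge j}$ that converge strongly to $m$ as $j\to\infty$. Let $\chi^{(j)}$ be the same combinations of the correctors. Then
\begin{equation}\label{eq:mazur}
X_1+U\chi^{(j)}-\chi^{(j)}\to m\quad\text{in }L^2,
\end{equation}
and \eqref{eq:grad} shows that $\delta_i=\sup_{j\ge i}\|\nabla\chi^{(j)}-\nabla\chi^{(i)}\|_{3/2}$ tends to zero.

\step{Step 2: Sublinearity.}
By \eqref{eq:mazur}, $\Sigma_nm-X_n=\lim_j(U^n\chi^{(j)}-\chi^{(j)})$ for each $n$. Fix $L\ge1$, put $R=L\sqrt n$, and write $\chi=\chi^{(j)}$. We decompose
\[
U^n\chi-\chi=\Big[\chi_n(X_n)-\chi_n+(1-\Sm_R)(\chi_n-\chi)\Big]+\Sm_R(\chi_n-\chi).
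\]
The bracket is linear in $\chi$, and its $L^1$ norm is at most $6\|\chi\|_1$. By Lemma~\ref{lem:incr}, Proposition~\ref{prop:mom} and \eqref{eq:smooth}, it is also at most $CR\|\nabla\chi\|_{3/2}$. We use the first bound for $\chi^{(i)}$ and the second for $\chi^{(j)}-\chi^{(i)}$.

The last term has $L^1$ norm at most $n\|\Sm_R(\chi_1-\chi)\|_1$. With $a(x)=x+\chi_1(x)$, we have
\[
\chi_1-\chi=\E_Y[X_1+U\chi-\chi]-\E_Y[a(X_1)-a(0)].
\]
The first term on the right tends to zero as $j\to\infty$, by \eqref{eq:mazur}. For the second, duality and Proposition~\ref{prop:sector}, with $p=\frac32$ and $r=4$, give
\[
\|\Sm_R\E_Y[a(X_1)-a(0)]\|_1\lesssim\sup_{\|f\|_\infty\le1}\|\nabla a\|_{3/2}\|\nabla\Sm_Rf\|_4\lesssim R^{-1},
\]
uniformly in $j$. Letting $j\to\infty$, we find
\[
\|X_n-\Sigma_nm\|_1\le6\|\chi^{(i)}\|_1+C\sqrt n\,(L\delta_i+L^{-1}).
\]
Divide by $\sqrt n$, and let first $n$, then $i$, then $L$ tend to infinity. This gives $\|X_n-\Sigma_nm\|_1=o(\sqrt n)$.

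\step{Step 3: Strong convergence.}
The sequence $|X_n|^2/n$ is uniformly integrable by Proposition~\ref{prop:mom}. So is $|\Sigma_nm|^2/n$, as one sees by approximating $m$ by bounded innovations. Hence $\|X_n-\Sigma_nm\|_2=o(\sqrt n)$.

In particular $\|\E_YX_n\|_2=o(\sqrt n)$, and \eqref{eq:abel} gives $\sqrt\lambda\,\|\chi^\lambda\|_2\to0$. With $n=\lceil1/\lambda\rceil$, \eqref{eq:mn} now gives
\[
\sqrt n\,\|m^\lambda-m\|_2\le\|X_n-\Sigma_nm\|_2+4\|\chi^\lambda\|_2=o(\sqrt n).
\]
Convergence of $\nabla\chi^\lambda$ follows from \eqref{eq:grad}.

Finally, $\E[m\otimes m]=\lim_n\E[X_n\otimes X_n]/n$ is a scalar matrix, because $W$ is isotropic. Taking expectations in \eqref{eq:grad} and letting $\lambda\to0$ gives $\E[m\otimes M]=I$. So $m\ne0$ and $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The martingale $\Sigma_nm$ has stationary square-integrable increments, which are ergodic by Lemma~\ref{lem:erg}. It therefore satisfies the invariance principle with covariance $2\kappa I$ \cite[Section 18]{Bil}. Proposition~\ref{prop:corr} transfers the convergence of finite-dimensional distributions to $X_n$.

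Since $X_{n+k}-X_n=U^nX_k$, Proposition~\ref{prop:mom} and Kolmogorov's criterion give tightness of the rescaled linear interpolation. On $[n,n+1]$, the path $X$ stays within $U^n\Lambda$ of $X_n$. As $\Lambda$ has all moments, $\eps\max_{n\le T/\eps^2}U^n\Lambda\to0$ in probability. This proves the convergence, and extends the moment bound to real $t\ge1$.
\end{proof}

\section{Averaging and proof of the main theorem}\label{sec:B}

In this section $\theta^\eps$ are adapted rough path solutions of \eqref{eq:main}, with $|\theta^\eps|$ and $|b^\eps|$ bounded by a deterministic constant independent of $\eps$. Implicit constants may depend on this bound, on the test functions and on the time horizon. We pass to microscopic variables:
\[
\vartheta_t(x)=\theta^\eps_{\eps^2t}(\eps x),\qquad\beta_t(x)=b^\eps_{\eps^2t}(\eps x),\qquad(f,f')_\eps=\eps^d\int ff'\,dx .
\]
Then $\vartheta_n$ is $\G_n$-measurable, and \eqref{eq:dual} becomes
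\begin{equation}\label{eq:micro}
(\vartheta_t,\psi)_\eps=(\vartheta_s,\psi\circ\Phi_{s,t})_\eps+\eps\int_s^t\big(\vartheta_r,\beta_r\cdot\nabla(\psi\circ\Phi_{r,t})\big)_\eps\,dr .
\end{equation}
This holds for all $\psi\in C^3_c$ simultaneously, so $\psi$ may be random.

Errors are estimated by stationarity and Fubini's theorem. For $\zeta\in C_c^\infty$, a random variable $F$, and random vectors $Z$, $Z'$,
\begin{equation}\label{eq:stat}
\begin{aligned}
\E\,\eps^d\!\int|\zeta(\eps x+Z_n(x))|\,|F_n(x)|\,dx&=\|\zeta\|_{L^1}\|F\|_1,\\
\E\,\eps^d\!\int|\zeta(\eps x+Z_n(x))-\zeta(\eps x+Z'_n(x))|\,|F_n(x)|\,dx&\lesssim\E\big[(1\wedge|Z-Z'|)\,|F|\big].
\end{aligned}
\end{equation}
In particular, \eqref{eq:micro} and Lemma~\ref{lem:flow} give
\begin{equation}\label{eq:short}
\|\<\theta^\eps_t-\theta^\eps_s,\zeta\>\|_1\lesssim\eps\qquad\text{for }|t-s|\le\eps^2 .
\end{equation}

We first show that the solution does not correlate with any stationary field.

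\begin{lemma}\label{lem:avg}
Let $r\in[0,1]$, $0\le s\le t$, $\zeta\in L^1(\R^d)$, and let $F\in L^1(\Omega)$ have mean zero. Then
\[
\eps^2\sum_{s\le\eps^2n<t}\big(\vartheta_{n+r},\zeta(\eps\,\cdot)F_n\big)_\eps\to0\quad\text{in }L^1(\Omega).
\]
\end{lemma}

\begin{proof}
The $L^1$ norm is at most $C\|\zeta\|_{L^1}\|F\|_1$. By Lemma~\ref{lem:erg} and the mean ergodic theorem, we may therefore assume that $\zeta\in C_c^\infty$ and $F=U_rf-f$ with $f\in\mathcal C$. Apply \eqref{eq:micro} on $[n+r,n+r+1]$ with $\psi=\zeta(\eps\,\cdot)f_{n+1}$. By \eqref{eq:stat} and Lemma~\ref{lem:flow},
\[
\big(\vartheta_{n+r+1},\zeta(\eps\,\cdot)f_{n+1}\big)_\eps=\big(\vartheta_{n+r},\zeta(\eps\,\cdot)(U_rf)_n\big)_\eps+O(\eps)\quad\text{in }L^1(\Omega).
\]
The sum telescopes, and the whole expression is $O(\eps)$.
\end{proof}

\begin{proposition}\label{prop:eff}
For $\varphi\in C_c^\infty$ and $0\le s\le t\le T$,
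\begin{equation}\label{eq:equi}
\limsup_{\eps\to0}\|\<\theta_t^\eps-\theta^\eps_s,\varphi\>\|_1\lesssim t-s .
\end{equation}
Suppose in addition that, for every $(t,x)$,
\begin{equation}\label{eq:bcont}
\lim_{(t',x')\to(t,x)}\ \limsup_{\eps\to0}\|b^\eps_t(x)-b^\eps_{t'}(x')\|_1=0 .
\end{equation}
Then, for every $t\ge0$,
\begin{equation}\label{eq:res}
\mathcal R^\eps_t(\varphi):=\<\theta^\eps_t-\theta^\eps_0,\varphi\>-\int_0^t\<\theta^\eps_r,b^\eps_r\cdot\nabla\varphi+\kappa\Delta\varphi\>\,dr\to0\quad\text{in }L^1(\Omega).
\end{equation}
\end{proposition}

\begin{proof}
Take $\lambda=\eps^2$, and write $\chi=\chi^\lambda$ and $z=m^\lambda+\lambda\chi$. By Proposition~\ref{prop:corr}, $\eps\|\chi\|_2\to0$ and $z\to m$ in $L^2$. All sums run over $s\le\eps^2n<t$.

\step{Step 1: The corrected test function.}
Set $\Psi_n(x)=\eps x+\eps\chi_n(x)$. For $r\in[0,1]$, put
\[
Z^r=\Phi_{r,1}(0)+\chi_1(\Phi_{r,1}(0)),\qquad\text{so that}\qquad
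I+\nabla Z^r=(I+\nabla\chi_1)(\Phi_{r,1}(0))\,\nabla\Phi_{r,1}(0).
\]
Formula \eqref{eq:micro} with $\psi=\varphi(\Psi_{n+1})$ reads
\begin{equation}\label{eq:block}
\begin{aligned}
(\vartheta_{n+1},\varphi(\Psi_{n+1}))_\eps&=\big(\vartheta_n,\varphi(\eps\,\cdot+\eps Z^0_n)\big)_\eps+\eps^2D_n,\\
D_n&=\int_0^1\big(\vartheta_{n+r},\nabla\varphi(\eps\,\cdot+\eps Z^r_n)\cdot(I+\nabla Z^r_n)\beta_{n+r}\big)_\eps\,dr .
\end{aligned}
\end{equation}
To justify this, first replace $\chi$ by an element of $\mathcal C$, so that $\psi\in C_c^\infty$. By \eqref{eq:stat}, \eqref{eq:PS} and Lemma~\ref{lem:flow}, each term is continuous in $\chi\in\mathbb H^{3/2}$ with values in $L^1(\Omega)$. We can thus pass to the limit.

By \eqref{eq:chi}, $\eps x+\eps Z^0_n=\Psi_n+\eps z_n$. We expand $\varphi$ to second order around $\Psi_n$. For an increment $v$, the Taylor remainder has $L^1(\R^d)$ norm at most $C|v|^2(1\wedge|v|)$. By the argument giving \eqref{eq:stat}, the remainders sum to at most $C\,\E[|z|^2(1\wedge\eps|z|)]$ in $L^1(\Omega)$, which tends to zero. The part $\lambda\chi$ of the first-order term contributes at most $C\eps\|\chi\|_1$. Summing \eqref{eq:block}, and using \eqref{eq:stat} and \eqref{eq:short}, we obtain
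\begin{equation}\label{eq:dec}
\<\theta^\eps_t-\theta^\eps_s,\varphi\>=\mathcal M+\frac{\eps^2}2\sum_n\big(\vartheta_n,\nabla^2\varphi(\eps\,\cdot):(m\otimes m)_n\big)_\eps+\eps^2\sum_nD_n+o(1)
\end{equation}
in $L^1(\Omega)$, where
\[
\mathcal M=\eps\sum_n\big(\vartheta_n,\nabla\varphi(\Psi_n)\cdot m^\lambda_n\big)_\eps .
\]
By Lemma~\ref{lem:avg} and \eqref{eq:short}, the second term in \eqref{eq:dec} equals $\kappa\int_s^t\<\theta^\eps_r,\Delta\varphi\>\,dr+o(1)$.

\step{Step 2: The martingale vanishes.}
Choose $\zeta\in C_c^\infty$ with $\zeta\ge|\nabla\varphi|$, and put $A_n=(1,\zeta(\Psi_n))_\eps$. These variables are $Y$-measurable and have mean $\int\zeta$. The flow preserves volume, so
\[
A_{n+1}=\E_Y(1,\zeta(\Psi_n+\eps z_n))_\eps .
\]
Taylor's formula and $\E_Ym^\lambda=0$ give $\|A_{n+1}-A_n\|_1\lesssim\eps^2$. Hence the $Y$-measurable event $\mathcal E_L=\{\max_{n\le T/\eps^2}A_n\le L\}$ has probability at least $1-C/L$.

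The summands of $\mathbf 1_{\mathcal E_L}\mathcal M$ are martingale differences for $(\G_n)$. Let $m'$ be a bounded innovation, and set
\[
\mathcal M'=\eps\sum_n(\vartheta_n,\nabla\varphi(\eps\,\cdot)\cdot m'_n)_\eps .
\]
Orthogonality, the Cauchy--Schwarz inequality in $x$, and \eqref{eq:stat} give, for $L\ge1$,
\begin{equation}\label{eq:MM}
\E\big[\mathbf 1_{\mathcal E_L}|\mathcal M-\mathcal M'|^2\big]\lesssim L\|m^\lambda-m'\|_2^2+L\|m'\|_\infty^2\,\eps\|\chi\|_1 .
\end{equation}

To estimate $\mathcal M'$ we treat each component of $m'$ separately, so we take $m'$ scalar. Let $c(x,y)=\E_Y[m'(x)m'(y)]$. Conditioning the $n$th summand on $\G_n$ and using the bound on $\vartheta_n$, we get
\[
\E|\mathcal M'|^2\lesssim\eps^{2d}\iint_{\ball_{C/\eps}^2}\E|c(x,y)|\,dx\,dy\lesssim\Big(\eps^{2d}\iint_{\ball_{C/\eps}^2}\E\,c(x,y)^2\,dx\,dy\Big)^{1/2}.
\]
Let $\tilde G_0$ be an independent copy of $G_0$, and put $\mu=m'(Y,G_0)\,m'(Y,\tilde G_0)$. Then $\E\mu=0$ and $\E\,c(x,y)^2=\E[\mu(x)\mu(y)]$. The right-hand side above is therefore $\|\eps^d\int_{\ball_{C/\eps}}\mu(x)\,dx\|_2$. It tends to zero, since $(Y,G_0,\tilde G_0)$ is mixing in space.

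In \eqref{eq:MM}, let $\eps\to0$, then $m'\to m$, then $L\to\infty$. We conclude that $\mathcal M\to0$ in probability.

By Proposition~\ref{prop:corr} and H\"older's inequality, $\nabla Z^r$ is bounded in $L^1$. Hence $\|D_n\|_1\lesssim1$. The left-hand side of \eqref{eq:dec} is deterministically bounded, so \eqref{eq:equi} follows.

\step{Step 3: The drift is unchanged.}
As $\eps\to0$, $\nabla Z^r$ converges in $L^1(\Omega)$ to some $F^r$, uniformly in $r$. Each $\nabla Z^r$ is a gradient, so $\E F^r=0$. Also $\eps\|Z^r\|_1\to0$. By \eqref{eq:stat},
\[
\eps^2\sum_nD_n=\int_s^t\<\theta^\eps_r,b^\eps_r\cdot\nabla\varphi\>\,dr+\int_0^1\eps^2\sum_n\big(\vartheta_{n+r},\nabla\varphi(\eps\,\cdot)\cdot F^r_n\beta_{n+r}\big)_\eps\,dr+o(1).
\]
We show that the second integral vanishes in the limit. Take a macroscopic space-time grid of mesh $\delta$. On each cell, replace $b^\eps$ by its value at a corner, and call the result $b^{\eps,\delta}$. For any $L$, the error in $L^1(\Omega)$ is at most
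\[
CL\int_0^{T+1}\!\!\int_{\operatorname{supp}\varphi}\E|b^\eps-b^{\eps,\delta}|\,dx\,dt+C\int_0^1\E\big[|F^r|\mathbf 1_{|F^r|>L}\big]\,dr .
\]
By \eqref{eq:bcont} and Fatou's lemma, this tends to zero if we let $\eps\to0$, then $\delta\to0$, then $L\to\infty$.

For fixed $\delta$, only finitely many cells meet the support of the integrand. For each $r$, each cell contributes a bounded random factor times an expression covered by Lemma~\ref{lem:avg}. Dominated convergence in $r$ shows that the contribution tends to zero.

Taking $s=0$ in \eqref{eq:dec}, we have shown that $\mathcal R^\eps_t(\varphi)\to0$ in probability. It is deterministically bounded, so it also converges in $L^1(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We begin with (ii).

\step{Step 1: The drift satisfies \eqref{eq:bcont}.}
The bound in $L^1\cap L^\infty$ makes $u^\eps$ bounded and log-Lipschitz in $x$, with deterministic constants. For fixed $x$, the kernel $K(x-\cdot)$ is a limit of $C_c^\infty$ functions in $L^1+L^\infty$. Together with \eqref{eq:equi}, this gives \eqref{eq:bcont}. Hence \eqref{eq:res} holds.

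\step{Step 2: Identification of limit points.}
Fix $t_0<T$ and a sequence $\eps\to0$. By \eqref{eq:res} and bounded convergence, we can pass to a subsequence with the following property. Almost surely, for all $\varphi$ in a countable dense subset of $C_c^\infty$, we have $\mathcal R^\eps_t(\varphi)\to0$ for $t=t_0$ and for almost every $t\le T$.

Fix such a realisation. Every subsequence has a further subsequence along which $\omega^\eps\rightharpoonup\bar\omega$ and $u^\eps\omega^\eps\rightharpoonup j$, weak-$*$ in $L^\infty([0,T]\times\R^2)$. By the definition of $\mathcal R^\eps$, the functions $\omega^\eps_t$ then converge weak-$*$ for almost every $t$ and for $t=t_0$. Their limit is the weakly continuous representative of $\bar\omega$.

The approximation of $K$ in Step 1 now shows that $u^\eps\to K*\bar\omega$ almost everywhere and boundedly. Hence $j=(K*\bar\omega)\bar\omega$. So $\bar\omega$ is a weak solution of \eqref{eq:NS} in $L^\infty([0,T];L^1\cap L^\infty)$.

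\step{Step 3: Conclusion.}
Such a solution is unique. Indeed, by Duhamel's formula, the difference $v$ of two of them satisfies
\[
\|v_t\|_{L^1\cap L^\infty}\lesssim\int_0^t(t-s)^{-1/2}\|v_s\|_{L^1\cap L^\infty}\,ds .
\]
Thus $\omega^\eps_{t_0}\rightharpoonup\omega_{t_0}$ almost surely along the first subsequence. By equicontinuity, $u^\eps_{t_0}\to u_{t_0}$ locally uniformly. The original sequence was arbitrary, so both convergences hold in probability. The deterministic bounds upgrade them to $L^q(\Omega)$.

For (i), condition \eqref{eq:bcont} is trivial. Steps 2 and 3 apply without the nonlinear term, using uniqueness of bounded solutions of the heat equation.
\end{proof}

\section{Discussion on the scaling}

In case (F), the field $\gamma W$ has the law of $W_{\gamma^{1/H}\cdot}$. The noise $\gamma\eps^{1-2H}W_t(x/\eps)$ therefore produces the viscosity $\gamma^{1/H}\kappa$. The Hurst parameter survives in this exponent and in the value of $\kappa$, while the time dependence $t^{2H-1}$ of the commutative case disappears. For $H=\frac12$ the tracer is exactly a Brownian motion, and we recover $2\kappa I=Q(0)$.

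The amplitude $\eps^{1-2H}$ is the only one that gives a nontrivial limit for the passive scalar. To see this, let $\gamma=\gamma_\eps$ vary, and take $t>0$ and $\theta_0\in L^1\cap L^\infty$. The displacement of each particle has the law of $\eps X_{\gamma_\eps^{1/H}t/\eps^2}$. By Theorem~\ref{thm:A} and Lemma~\ref{lem:flow}, its modulus tends in probability to zero if $\gamma_\eps\to0$, and to infinity if $\gamma_\eps\to\infty$. Accordingly, $\<\theta^\eps_t,\varphi\>$ tends to $\<\theta_0,\varphi\>$ or to $0$. In particular, a small-scale noise of fixed amplitude has no effect in the limit when $H>\frac12$, and disperses the scalar instantly when $H<\frac12$.

The argument gives neither a rate of convergence nor a closed formula for $\kappa$. It uses that the spatial spectrum is continuous, so periodic noises are not covered. We have also not treated the range $H\le\frac13$.

\begin{thebibliography}{KLO12}

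\bibitem[Agr26]{Agr} A.~Agresti. On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140, 2026.

\bibitem[BG17]{BG} I.~Bailleul and M.~Gubinelli. Unbounded rough drivers. \emph{Ann. Fac. Sci. Toulouse Math.}, 26, 2017.

\bibitem[Bil99]{Bil} P.~Billingsley. \emph{Convergence of Probability Measures}. Second edition, Wiley, 1999.

\bibitem[Bis84]{Bis} J.-M.~Bismut. \emph{Large Deviations and the Malliavin Calculus}. Birkh\"auser, 1984.

\bibitem[CF25]{CF} P.~Cifani and F.~Flandoli. Diffusion properties of small-scale fractional transport models. Preprint, 2025.

\bibitem[CLL13]{CLL} T.~Cass, C.~Litterer and T.~Lyons. Integrability and tail estimates for Gaussian rough differential equations. \emph{Ann. Probab.}, 41, 2013.

\bibitem[FGL21a]{FGL} F.~Flandoli, L.~Galeati and D.~Luo. Scaling limit of stochastic 2D Euler equations with transport noises to the deterministic Navier--Stokes equations. \emph{J. Evol. Equ.}, 21, 2021.

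\bibitem[FGL21b]{FGL2} F.~Flandoli, L.~Galeati and D.~Luo. Quantitative convergence rates for scaling limit of SPDEs with transport noise. arXiv:2104.01740, 2021.

\bibitem[FH20]{FH} P.~K.~Friz and M.~Hairer. \emph{A Course on Rough Paths}. Second edition, Springer, 2020.

\bibitem[FK99]{FK} A.~Fannjiang and T.~Komorowski. Turbulent diffusion in Markovian flows. \emph{Ann. Appl. Probab.}, 9, 1999.

\bibitem[FL21]{FL} F.~Flandoli and D.~Luo. High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields}, 180, 2021.

\bibitem[FR25]{FR} F.~Flandoli and F.~Russo. Stochastic transport by Gaussian noise. arXiv:2305.19293, version of October 2025.

\bibitem[FV10]{FV} P.~K.~Friz and N.~B.~Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem[Gal20]{Gal} L.~Galeati. On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 8, 2020.

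\bibitem[KLO12]{KLO} T.~Komorowski, C.~Landim and S.~Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.

\bibitem[Kor99]{Kor} L.~Koralov. Transport by time dependent stationary random flows. \emph{Comm. Math. Phys.}, 199, 1999.

\bibitem[KP97]{KP} T.~Komorowski and G.~Papanicolaou. Motion in a Gaussian incompressible flow. \emph{Ann. Appl. Probab.}, 7, 1997.

\bibitem[KT17]{KT} G.~Kozma and B.~T\'oth. Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices. \emph{Ann. Probab.}, 45, 2017.

\bibitem[KV86]{KV} C.~Kipnis and S.~R.~S.~Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.}, 104, 1986.

\bibitem[LOY98]{LOY} C.~Landim, S.~Olla and H.-T.~Yau. Convection--diffusion equation with space--time ergodic random flow. \emph{Probab. Theory Related Fields}, 112, 1998.

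\bibitem[LS26]{LS} X.-M.~Li and S.~Sobczak. Navier--Stokes with a fractional transport noise as a limit of multi-scale dynamics. arXiv:2601.21762, 2026.

\bibitem[LT26]{LT} E.~Luongo and F.~Triggiano. Averaging dynamics and Wong--Zakai approximations for a fast-slow Navier--Stokes system driven by fractional Brownian motion. arXiv:2602.08680, 2026.

\bibitem[LZ88]{LZ} T.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}, 157--158, 1988.

\bibitem[MP94]{MP} C.~Marchioro and M.~Pulvirenti. \emph{Mathematical Theory of Incompressible Nonviscous Fluids}. Springer, 1994.

\bibitem[Nua06]{Nua} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

\bibitem[PS76]{PS} S.~C.~Port and C.~J.~Stone. Random measures and their application to motion in an incompressible fluid. \emph{J. Appl. Probab.}, 13, 1976.

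\end{thebibliography}
\end{document}
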